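\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\cC}{\mathcal{C}}
\def\mn{\medskip\noindent}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Rmk}[Theo]{Remark}

\begin{document}
\title{Strong and weak survival of the contact process\\ on a Galton--Watson tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the contact process on a Galton--Watson tree. The infection can survive when its rate exceeds a critical value $\lambda_1$, and can return to the root infinitely often when the rate exceeds $\lambda_2$. Liggett, Schinazi and Schweinsberg (2008) analyzed a contact process with mutations by giving each type its own Poisson clocks. We impose artificial types on the basic contact process and use a similar device to find $\lambda_2$, up to an absolute constant factor, for every offspring distribution with finite mean at least $2$. We also show that $\lambda_1<\lambda_2$ when the offspring distribution is Poisson with mean at least $19$ or geometric with mean at least $26$. The main step is a comparison, valid on every tree, between the time that sites spend infected and the generating function of the finite subtrees.
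\end{abstract}

\footnotetext{{\it Key words and phrases}: contact process, Galton--Watson tree, weak survival, strong survival, subtree generating function. {\it Mathematics Subject Classification}: 60K35, 60J80.}

\section{Introduction}

Let $T$ be a locally finite tree with root $o$. In the contact process on $T$, an infected site recovers at rate $1$ and infects each neighbor at rate $\lambda$. Write $A_t$ for the infected set at time $t$, and take $A_0=\{o\}$. The process \emph{survives} if, with positive probability, $A_t$ is never empty. It \emph{survives strongly} if, with positive probability, $o\in A_t$ at arbitrarily large times. It \emph{survives weakly} if it survives but not strongly. The critical values for survival and strong survival are denoted by $\lambda_1\le\lambda_2$.

On the homogeneous tree of degree $d+1\geq 3$ the two values differ, as was shown by Pemantle (1992), Liggett (1996) and Stacey (1996). For large $d$, they have orders $1/d$ and $1/\sqrt d$. Liggett (1999) gives a full account. Finer results on $\lambda_2$ for regular and periodic trees are in Huang and Durrett (2020b) and Fernley (2026).

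Much less is known about $\lambda_2$ on a Galton--Watson tree. Pemantle (1992) bounded it from above, using the fact that vertices of high degree hold the infection for a long time. Huang and Durrett (2020a) improved his bound for geometric offspring, and proved that $\lambda_2=0$ if the offspring distribution has no exponential moment. Bhamidi, Nam, Nguyen and Sly (2021) proved that $\lambda_1>0$ otherwise, and Nam, Nguyen and Sly (2022) found the asymptotics of $\lambda_1$ for concentrated distributions with large mean. Pemantle and Stacey (2001) gave Galton--Watson trees with bounded degrees on which $\lambda_1<\lambda_2$. When the degrees are unbounded, however, the usual comparison with branching random walk gives nothing. To our knowledge, the only available lower bound on $\lambda_2$ has been $\lambda_1$, and no such tree was known to have a weak survival phase. Komj\'athy, Seiler and Valesin (2026) note that it is in general unknown whether $\lambda_1<\lambda_2$.

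Here we determine the order of $\lambda_2$ for every offspring distribution with finite mean at least $2$. We also establish weak survival for a large class of distributions with unbounded support. The results are stated in Section 2.

The method resembles one in Liggett, Schinazi and Schweinsberg (2008). They study a process with mutations that is not monotone. To bound it from above, they drive each type by its own Poisson processes and remove the other types from its way, so that the types become independent. They also show that separate recovery clocks are more favorable to the infection than shared ones, and use this to prove weak survival by bounding the time that a site spends infected. The basic contact process has no types, but we are free to introduce them. We count an infection entering a subtree as a new type if none of the earlier infections in that subtree will ever come back out. Giving these types independent clocks leads to a comparison that holds on any tree. It is proved in Section 3, and applied to Galton--Watson trees there and in Section 4. Section 5 contains the matching upper bound on $\lambda_2$.

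\section{Phase transitions}

Let $T$ be a Galton--Watson tree whose offspring variable $\xi$ has mean $m\in(1,\infty)$. Probabilities for the contact process include the average over $T$. The resulting critical values are almost surely those of the tree itself when it is infinite; see Pemantle (1992) or Huang (2020). Define
$$\Psi(z)=\inf_{0<\theta\le 1}z^{\theta}E\big[\xi e^{\theta z\xi}\big],\qquad z_*=\sup\{z>0:\Psi(z)<1\},$$
with $\sup\emptyset=0$. The function $\Psi$ is nondecreasing.

\begin{Theo}\label{main}
Suppose that $m\ge 2$. There is an absolute constant $C$ for which the following hold.
\begin{enumerate}
\item If $\lambda<\sqrt{z_*/24}$, then the process does not survive strongly.
\item If $\lambda>C\sqrt{z_*}$, then the process survives strongly.
\end{enumerate}
\end{Theo}

\noindent The two parts are proved in Sections 4 and 5.

Thus $\lambda_2$ has the order of $\sqrt{z_*}$, uniformly over all these offspring distributions. Note that $z_*>0$ exactly when $\xi$ has an exponential moment. Since $\Psi(z)\ge m\min(z,1)$, we always have $z_*\le 1/m$, and therefore $\lambda_2\le C/\sqrt m$. Small values of $\theta$ in the definition of $\Psi$ account for the effect of rare vertices of high degree.

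Our second result has explicit constants. Put
$$\gamma=\sup_{w>0}\frac{w}{E(1+w)^{\xi}}.$$

\begin{Theo}\label{weak}
If $\frac1{m-1}<\lambda<\sqrt{\gamma/6}$, then the process survives weakly. More precisely, $\lambda_1\le\frac1{m-1}$ and $\lambda_2\ge\sqrt{\gamma/6}$.
\end{Theo}

For the Poisson distribution $\gamma=1/(em)$, so $\lambda_1<\lambda_2$ when $m\ge19$. For the geometric distribution on $\{0,1,2,\dots\}$ we have $\gamma=1/(4m)$, so $\lambda_1<\lambda_2$ when $m\ge 26$. In both families $\lambda_2$ has order $1/\sqrt m$, as on a homogeneous tree. In general, if $Ee^{\xi/L}\le2$, then the choice $w=1/L$ shows that there is a weak survival phase whenever
$$(m-1)^2>12L.$$
We make no claim about weak survival for smaller means, and we do not identify the sharp constant in Theorem \ref{main}.

The lower bounds on $\lambda_2$ follow from a statement about a fixed tree. Let
$$G(o,w)=\int_0^\infty P(w\in A_t)\,dt,\qquad Q_T(z)=\sum_{U}z^{|U|-1},$$
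where the sum is over the finite connected sets $U\subset T$ that contain $o$.

\begin{Theo}\label{compare}
For every locally finite rooted tree $T$ and every $\lambda>0$,
$$\sum_{w\in T}G(o,w)^2\le Q_T(6\lambda^2).$$
In particular, the process does not survive strongly if $Q_T(6\lambda^2)<\infty$.
\end{Theo}

\noindent Theorems \ref{compare} and \ref{weak} are proved at the end of Section 3.

\section{Comparison between the contact process and the subtree generating function}

We use the graphical representation. Each site carries recovery marks at rate $1$, and sends arrows to each neighbor at rate $\lambda$. An arrow is regarded as a mark at the site that it leaves. A path moves forward in time, may follow arrows, and does not cross recovery marks. We write $p_t(x,w)$ for the probability of a path from $(x,0)$ to $(w,t)$. By duality, $p_t(x,w)=p_t(w,x)$; see Part I of Liggett (1999).

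Let $S$ be a finite tree with root $v$. At $v$ we add two independent Poisson processes of rate $\lambda$, called \emph{inputs} and \emph{outputs}. They play the role of arrows from and to a parent of $v$. Let $\omega$ denote the system of recovery marks, arrows and outputs. The \emph{cluster} of a set of times $I$ is the set of space-time points that can be reached by paths in $S$ from $\{v\}\times I$.

We start with a standard property of this representation.

\begin{Lemma}\label{resample}
Let $\cC$ be the cluster of a fixed finite set of times. Form $\tilde\omega$ from $\omega$ by replacing the marks in $\cC$ with those of an independent copy $\omega'$. Then $\tilde\omega$ has the law of $\omega$, and is independent of $\cC$ and of the marks of $\omega$ in $\cC$. A path of $\omega$ that ends outside $\cC$ is a path of $\tilde\omega$.
\end{Lemma}

\begin{proof}
A mark at $(x,t)$ counts as lying in $\cC$ if $(x,t-)\in\cC$. Exchange $\omega$ and $\omega'$ at all such points. The decision to exchange at time $t$ depends only on the strict past. The new point processes therefore have the same constant intensities as the old ones, and have no common jumps. Hence they again form two independent copies of $\omega$. One copy is $\tilde\omega$. The other agrees with $\omega$ in $\cC$, so it determines $\cC$ and its marks. For the last statement, note that a path of $\omega$ cannot leave $\cC$ once it has entered.
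\end{proof}

We now define types. Let $a$ be the first input. Let $r$ be the first time $t\ge a$ such that the cluster of the inputs in $[0,t]$ contains no output later than $t$. The inputs in $[a,r]$ make up the \emph{first type}. Let $\cC$ be their cluster, and put
$$b=r-a,\qquad y=\lambda Eb,\qquad D(w)=E\int_0^\infty 1_{\{(w,t)\in\cC\}}\,dt.$$
These expectations are finite. Indeed, the first type has ended and its cluster has died after a unit time interval that contains a recovery mark at every site and no arrow or input. Since $\cC$ contains the cluster of $a$, the function $G_S$ for the process on $S$ satisfies
\begin{equation}\label{GD}
G_S(v,w)\le D(w).
\end{equation}

The next lemma gives each type its own clocks. It resembles the construction in the proof of Theorem 1.2 of Liggett, Schinazi and Schweinsberg (2008).

\begin{Lemma}\label{types}
On an enlarged probability space there are times $0=r_0<s_1\le r_1<s_2\le r_2<\cdots$ and space-time sets $\cC_1,\cC_2,\dots$ with the following properties.

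\noindent (a) The gaps $s_j-r_{j-1}$ are exponential with rate $\lambda$. The pairs $(r_j-s_j,\cC_j-s_j)$ are distributed as $(b,\cC-a)$, where subtraction from a set means a shift in time. All of these gaps and pairs are independent.

\noindent (b) If a path leads from an input before $t$ to an output after $t$, then $t\in\bigcup_j[s_j,r_j]$.

\noindent (c) The cluster of the inputs before $t$ is contained in $\bigcup_{j:s_j<t}\cC_j$.
\end{Lemma}

\begin{proof}
Set $(s_1,r_1,\cC_1)=(a,r,\cC)$ and $\omega^1=\omega$. Obtain $\omega^2$ by resampling $\omega^1$ in $\cC_1$. Given the inputs, the event that the first type has exactly $k$ inputs is determined by the marks in the cluster of the first $k$ inputs. Applying Lemma \ref{resample} for each $k$, we see that $\omega^2$ has the law of $\omega$ and is independent of the inputs together with $(r_1,\cC_1)$. Given $\omega$, the time $r_1$ is a stopping time for the inputs. So after $r_1$, the inputs and $\omega^2$ form a fresh copy of the original system, independent of $(s_1,r_1,\cC_1)$. Let $(s_2,r_2,\cC_2)$ be the first type of this copy. Resample in $\cC_2$ to get $\omega^3$, and continue. This proves (a).

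Every input lies in some $[s_j,r_j]$. Consider a path of $\omega$ from such an input to a point $p$. If $p\notin\cC_1$, it is a path of $\omega^2$. If also $p\notin\cC_2$, it is a path of $\omega^3$, and so on. A path of $\omega^j$ from this input ends in $\cC_j$. Hence $p\in\cC_i$ for some $i\le j$, which gives (c).

Suppose that $p$ is an output of $\omega$, and take the least such $i$. Then $p$ is an output of $\omega^i$ lying in $\cC_i$, so it occurs by time $r_i\le r_j$. The whole path thus takes place during $[s_j,r_j]$, which gives (b).
\end{proof}

Let $S_1,\dots,S_n$ be the subtrees rooted at the children of $v$. Let $y_i$ and $D_i$ be the quantities defined above for $S_i$, and set
$$\Pi=\prod_{i=1}^n(1+y_i).$$
To relate $S$ to its subtrees, we treat $v$ as permanently infected until they are all idle at once. This idea is due to Bhamidi, Nam, Nguyen and Sly (2021), for whom a subtree is idle only when it contains no infection at all.

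\begin{Lemma}\label{recursion}
We have $y\le\lambda\Pi$ and $D(v)\le\Pi$. For $w\in S_i$,
$$D(w)\le\frac{\lambda\Pi}{1+y_i}\,D_i(w).$$
\end{Lemma}

\begin{proof}
Shift time so that $a=0$. The arrows from $v$ into $S_i$ are inputs for $S_i$, and the arrows from $S_i$ to $v$ are outputs. Apply Lemma \ref{types} to each $S_i$, independently, obtaining $(s_{ij},r_{ij},\cC_{ij})$. Call $S_i$ \emph{idle} at times outside $\bigcup_j[s_{ij},r_{ij}]$. Let $\sigma$ be the first recovery mark of $v$ at which all the subtrees are idle, and let $J_i=\#\{j:s_{ij}<\sigma\}$.

The recovery marks of $v$ at which all subtrees are idle form a renewal process with first epoch $\sigma$. By Lemma \ref{types}(a), the probability that $S_i$ is idle at time $t$ tends to $1/(1+y_i)$. By independence, these marks have asymptotic rate $1/\Pi$. The times $s_{ij}$, $j\ge1$, have asymptotic rate $\lambda/(1+y_i)$. The renewal and renewal-reward theorems now give
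\begin{equation}\label{kac}
E\sigma=\Pi,\qquad EJ_i=\frac{\lambda\Pi}{1+y_i}.
\end{equation}

A path that starts at $v$ during $[0,\sigma)$ cannot be at $v$ at time $\sigma$, because of the recovery mark. It cannot return to $v$ later either. To do so it would have to enter some $S_i$ before $\sigma$ and leave after $\sigma$, contrary to Lemma \ref{types}(b). It follows that $b\le\sigma$ and, by Lemma \ref{types}(c), that
$$\cC\subset\big(\{v\}\times[0,\sigma)\big)\cup\bigcup_i\ \bigcup_{j\le J_i}\cC_{ij}.$$
The first two claims follow from (\ref{kac}). The event $\{j\le J_i\}=\{s_{ij}<\sigma\}$ is independent of $\cC_{ij}-s_{ij}$. Therefore $D(w)\le D_i(w)EJ_i$ for $w\in S_i$, and (\ref{kac}) gives the last claim.
\end{proof}

We need a better bound on $y$ when it is small. A type has positive length only if the infection both enters and leaves $S$, and this produces a factor $\lambda^2$.

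\begin{Lemma}\label{bubble}
We have $y\le(1+y)\,\lambda^2\sum_{w\in S}D(w)^2$.
\end{Lemma}

\begin{proof}
Let $\ell$ be the time of the last output in the cluster of time $0$, with $\ell=0$ if there is none. It is at most the sum of all the output times in that cluster. Splitting a path at an intermediate time, and then using duality and (\ref{GD}), we get
\begin{align}
E\ell&\le\lambda\int_0^\infty t\,p_t(v,v)\,dt=\lambda\int_0^\infty\!\!\int_0^\infty p_{s+t}(v,v)\,ds\,dt\nonumber\\
&\le\lambda\sum_w\int_0^\infty\!\!\int_0^\infty p_s(v,w)p_t(w,v)\,ds\,dt\le\lambda\sum_wD(w)^2.\label{ell}
\end{align}

Let $a_1<a_2<\cdots$ be the inputs, and let $\kappa$ be the number of them in the first type. Given $\omega$, the time $r$ is a stopping time for the inputs, so $E\kappa=1+\lambda Eb=1+y$. Let $\ell_k$ be the time from $a_k$ to the last output that is reached from $a_k$ but not from $a_1,\dots,a_{k-1}$, with $\ell_k=0$ if there is none. By the definition of $r$, the intervals $[a_k,a_k+\ell_k]$ with $k\le\kappa$ cover $[a,r]$. Hence $b\le\sum_{k\le\kappa}\ell_k$.

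The event $\{k\le\kappa\}$ is determined by the inputs and by the marks in the cluster of $\{a_1,\dots,a_{k-1}\}$. By Lemma \ref{resample}, $\ell_k$ is at most a copy of $\ell$ that is independent of these. Thus $Eb\le E\kappa\,E\ell$. Multiply by $\lambda$ and use (\ref{ell}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}.]
For a finite tree $S$ as above, put
$$Z=\lambda^2\Big(\Pi^2+\sum_{w\ne v}D(w)^2\Big),$$
and let $Z_i$ be the same quantity for $S_i$. Lemmas \ref{recursion} and \ref{bubble} give
$$\lambda^2\sum_wD(w)^2\le Z,\qquad y\le\sqrt Z,\qquad y\le(1+y)Z.$$
If $Z\ge1/4$, then $(1+y)^2\le(1+\sqrt Z)^2\le1+5Z$. If $Z\le1/4$, then $(1+y)^2\le(1-Z)^{-2}\le1+5Z$. The same bounds hold for each $S_i$. Using Lemma \ref{recursion} again,
\begin{align*}
Z&\le\lambda^2\Big[\prod_i(1+y_i)^2+\sum_iZ_i\prod_{j\ne i}(1+y_j)^2\Big]\\
&\le\lambda^2\Big[\prod_i(1+5Z_i)+\sum_iZ_i\prod_{j\ne i}(1+5Z_j)\Big]\le\lambda^2\prod_i(1+6Z_i).
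\end{align*}
On the other hand, splitting a connected set at the root gives
\begin{equation}\label{Qrec}
Q_S(z)=\prod_i\big(1+zQ_{S_i}(z)\big).
\end{equation}
By induction on the height of $S$, we obtain $Z\le\lambda^2Q_S(6\lambda^2)$. With (\ref{GD}), this proves the inequality for finite trees. Every path visits finitely many sites, so the general case follows by monotone convergence.

If $Q_T(6\lambda^2)<\infty$, then the root is infected for a finite total time almost surely. Each infection of the root lasts for an independent exponential time, so there are only finitely many of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}.]
Keep only the transmissions from a vertex to its children that occur during its first infection. The vertices reached in this way form a Galton--Watson process with mean $m\lambda/(1+\lambda)$. This exceeds $1$ when $\lambda>1/(m-1)$, so $\lambda_1\le1/(m-1)$.

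Now let $z=6\lambda^2<\gamma$, and choose $w>0$ with $zE(1+w)^\xi\le w$. Let $T_n$ consist of generations $0,\dots,n$ of $T$, and put $W_n=zQ_{T_n}(z)$. Then $W_0=z\le w$, and (\ref{Qrec}) gives
$$EW_{n+1}=zE(1+EW_n)^{\xi}.$$
Hence $EW_n\le w$ for all $n$, and $Q_T(z)<\infty$ almost surely. Theorem \ref{compare} applies.
\end{proof}

\begin{Rmk}
{\em The recursion of Bhamidi, Nam, Nguyen and Sly (2021) bounds the mean extinction time on a finite tree by $Q_T(\lambda)$. A bound of that kind excludes survival altogether, so it cannot reach into a weak survival phase. Theorem \ref{compare} replaces $\lambda$ by a multiple of $\lambda^2$. On a tree with $n$ vertices it bounds the mean extinction time by $\sum_wG(o,w)\le(nQ_T(6\lambda^2))^{1/2}$.}
\end{Rmk}

\section{Proof of Theorem 1.1}

The mean of $Q_T$ can be infinite because of rare vertices of high degree, so we use a fractional moment. For $0<\eta\le1$, let $\varphi(x)=(1+x)^\eta-1$. This function is concave and vanishes at $0$, so it is subadditive and $\varphi(x)\le\eta x$. Also, for $0<u\le1$,
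\begin{equation}\label{phi}
\varphi(ux)=(1+ux)^\eta-1\le(u+ux)^\eta-u^\eta=u^\eta\varphi(x),
\end{equation}
since $(s+ux)^\eta-s^\eta$ is nonincreasing in $s$.

\begin{proof}[Proof of Theorem 1.1.]
Let $z=24\lambda^2<z_*$, and choose $\theta\in(0,1]$ with $z^\theta E[\xi e^{\theta z\xi}]<1$. Then $z^\theta<1/m\le1/2$. Put $u=z/4=6\lambda^2$ and $\eta=\min(2\theta,1)$. If $\theta\le1/2$, then $u^\eta\le z^{2\theta}\le z^\theta/2$. If $\theta>1/2$, then $u^\eta=z/4\le z^\theta/4$. In both cases,
\begin{equation}\label{half}
u^\eta E\big[\xi e^{\theta z\xi}\big]\le\frac12\qquad\mbox{and}\qquad\eta u\le\frac{\theta z}2.
\end{equation}

Let $W_n=uQ_{T_n}(u)$ and $\Phi_n=E\varphi(W_n)$. By (\ref{Qrec}), $W_{n+1}$ has the law of
$$u+u\Big(\prod_{i=1}^{\xi}(1+W_{n,i})-1\Big),$$
where the $W_{n,i}$ are independent copies of $W_n$, independent of $\xi$. Subadditivity and (\ref{phi}) give
$$\Phi_{n+1}\le\eta u+u^\eta\big(E(1+\Phi_n)^\xi-1\big)\le\eta u+u^\eta\,\Phi_n\,E\big[\xi e^{\Phi_n\xi}\big].$$
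Since $\Phi_0\le\eta u$, it follows from (\ref{half}) by induction that $\Phi_n\le\theta z$ for all $n$. Therefore $Q_T(6\lambda^2)<\infty$ almost surely, and Theorem \ref{compare} completes the proof.
\end{proof}

\section{Proof of Theorem 1.2}

In this section we follow the general plan of Pemantle (1992): stars hold the infection and pass it to one another. Estimates like the first lemma appear there and in Huang and Durrett (2020a), and the function in the proof is a variant of theirs. We include the proof because we need constants that are uniform in $\lambda$ and in the size of the star.

\begin{Lemma}\label{star}
There is an absolute constant $c\in(0,1)$ with the following property. Let $\lambda\le1$, and start the process on a star with $K$ leaves from its center. For every $t\le e^{c\lambda^2K}$, the center is infected at time $t$ with probability at least $c$.
\end{Lemma}

\begin{proof}
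For $t\le2$ the probability is at least $e^{-2}$. By taking $c$ small, we may therefore assume that $\lambda^2K$ exceeds any given absolute constant. Let $N=\lfloor\lambda K/4\rfloor$, and let $n$ be the number of infected leaves. Set $F=(1+\lambda/2)^{-\min(n,N)}$ when the center is infected, and let $F$ be twice this when it is healthy. Write $\mathcal L$ for the generator.

If the center is healthy, then $\mathcal LF/F\le\lambda n/2-\lambda n/2=0$. If it is infected and $n<N$, then
$$\frac{\mathcal LF}{F}=-\frac{\lambda^2(K-n)}{2+\lambda}+\frac{\lambda n}2+1\le1-\frac{\lambda^2K}8\le0.$$
If it is infected and $n\ge N$, then
$$\mathcal LF\le(1+\lambda N/2)(1+\lambda/2)^{-N}\le(1+\lambda^2K/8)e^{-\lambda^2K/24}\le\tfrac14e^{-\lambda^2K/48}.$$
Since $F_0=1$, we get $EF_s\le5/4$ for $s\le e^{\lambda^2K/48}$, and so $P(F_s<3/2)\ge1/6$.

When $F_s<3/2$, either the center is infected or $n>1/(2\lambda)$. During the next unit of time, the center has no recovery mark with probability $e^{-1}$. Independently, each infected leaf has no recovery mark and sends an arrow to the center with probability at least $\lambda/5$. In either case, the center is infected at time $s+1$ with conditional probability at least $e^{-1}(1-e^{-1/10})$. Take $s=t-1$.
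\end{proof}

\begin{Lemma}\label{two}
Let $\lambda\le1$. Join the centers $x$ and $x'$ of two stars with $K$ leaves by a path of length $d$. There is a time $s\ge1$, depending only on $\lambda$, $K$ and $d$, such that on this graph
$$p_s(x,x')=p_s(x',x)\ge\pi:=\frac{c^3}2\min\big\{1,(\lambda/24)^de^{c\lambda^2K}\big\}.$$
\end{Lemma}

\begin{proof}
Put $\tau=e^{c\lambda^2K}$, $J=\lceil\tau/d\rceil$ and $s=Jd$. For $0\le j<J$, let $B_j$ be the event that $(x,jd)$ leads to $(x',(j+1)d)$ along the connecting path. These events are independent, and have a common probability
$$u\ge\big(e^{-2}(1-e^{-\lambda})\big)^d\ge(\lambda/12)^d.$$
Start the process from $x$, and let $X$ count the $j$ for which $x\in A_{jd}$ and $B_j$ occurs. By Lemma \ref{star}, $EX\ge cJu$. Since $X\le\sum_j1_{B_j}$, we also have $EX^2\le Ju+(Ju)^2$. The Cauchy--Schwarz inequality gives
$$P(X\ge1)\ge\tfrac12c^2\min(1,Ju).$$
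After the first success, less than $\tau$ remains until time $s$. Apply the Markov property and Lemma \ref{star} to the star at $x'$, and note that $Ju\ge\tau(\lambda/24)^d$.
\end{proof}

The next proof uses an out-and-back recursion of the kind found in Pemantle (1992) and Salzano and Schonmann (1998). We average it over the tree, so that only the mean number of stars at a given distance matters.

\begin{Lemma}\label{criterion}
There is an absolute constant $\alpha\in(0,1/2]$ with the following property. If $\lambda\le1$ and
\begin{equation}\label{crit}
k\,m^{d-1}P(\xi\ge k)\,\min\big\{1,(\alpha\lambda)^de^{\alpha\lambda^2k}\big\}^2>\frac1\alpha
\end{equation}
for some real $k\ge2$ and some integer $d\ge1$, then the process survives strongly.
\end{Lemma}

\begin{proof}
Let $K=\lfloor k/2\rfloor\ge k/4$, and take $s$ and $\pi$ from Lemma \ref{two}. For small enough $\alpha$, (\ref{crit}) implies
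\begin{equation}\label{super}
\pi^2Km^{d-1}P(\xi\ge k)>1.
\end{equation}
Let $T^*$ be the random tree whose root has $2K$ children, of which $K$ are leaves and the other $K$ carry independent copies of $T$. Any vertex with at least $k$ children is the root of a copy of $T^*$. To obtain it, keep the first $K$ children as leaves and the next $K$ with all their descendants. Let $f_n$ be the probability, averaged over $T^*$, that the process on $T^*$ has its root infected at time $2ns$. Thus $f_0=1$.

Call a vertex in generation $d$ of $T^*$ a \emph{target} if it has at least $k$ children. The mean number of targets is $Km^{d-1}P(\xi\ge k)$. Let $H$ be the finite tree made of the root, the targets, the paths joining them, and the $K$ designated leaves at the root and at each target. Given $H$, the copies of $T^*$ rooted at the targets are independent and have the law of $T^*$.

Run the process in $H$ during $[0,s]$, and let $Y$ be the number of targets infected at time $s$. By Lemma \ref{two} and (\ref{super}), $\pi EY>1$. During $[s,(2n+1)s]$, restart the process from each of these targets, within its own copy of $T^*$. Given the first stage, each is infected at the end of this period with probability $f_n$, independently of the others. If at least one is infected, then Lemma \ref{two}, applied in $H$, shows that the root is infected at time $(2n+2)s$ with conditional probability at least $\pi$. Hence
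$$f_{n+1}\ge\psi(f_n),\qquad\mbox{where }\psi(f)=\pi E\big[1-(1-f)^Y\big].$$
The function $\psi$ is increasing, and $\psi(f)/f\to\pi EY>1$ as $f\downarrow0$. Choose $f_*\in(0,1)$ with $\psi(f_*)\ge f_*$. By induction, $f_n\ge f_*$ for every $n$. So the root of $T^*$ is infected at arbitrarily large times with probability at least $f_*$. The lemma follows because the root of $T$ has at least $k$ children with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem 1.2.]
Suppose that $0<\lambda\le1/2$ and that the process does not survive strongly. We will show that $\Psi(\epsilon\lambda^2)<1$ for an absolute constant $\epsilon>0$. The constants $C_1,C_2,C_3$ below are also absolute. Put
$$L=\log\frac1{\alpha\lambda},\qquad k_1=\frac L{\alpha\lambda^2}.$$
By Lemma \ref{criterion}, (\ref{crit}) fails for all $k$ and $d$.

First take $d=1$ and $\lambda^{-2}\le k\le k_1$. This gives
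$$P(\xi\ge k)\le\alpha^{-3}e^{-2\alpha\lambda^2k}.$$
The same bound holds for $0\le k\le\lambda^{-2}$, where its right side exceeds $1$. Integrating, we find that
\begin{equation}\label{low}
E\big[\xi e^{\alpha\lambda^2\xi};\,\xi<k_1\big]\le C_1\lambda^{-2}.
\end{equation}

Next take $k=dk_1$, so that the minimum in (\ref{crit}) equals $1$. This gives $dk_1P(\xi\ge dk_1)\le\alpha^{-1}m^{1-d}$ for every $d\ge1$. Split the range of $\xi$ into the intervals $[dk_1,(d+1)k_1)$. For any $\delta\ge0$ with $e^{2\delta k_1}\le m^{1/2}$, we get
\begin{equation}\label{high}
E\big[\xi e^{\delta\xi};\,\xi\ge k_1\big]\le\frac2\alpha\sum_{d\ge1}m^{1-d}e^{2\delta dk_1}\le\frac7\alpha\,m^{1/2},
\end{equation}
where the last step uses $m\ge2$. By (\ref{low}) and the case $\delta=0$ of (\ref{high}), $m\le C_1\lambda^{-2}+7\alpha^{-1}m^{1/2}$. Therefore
\begin{equation}\label{mean}
m\le C_2\lambda^{-2}.
\end{equation}

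Fix $B\ge1$ with $8\alpha^{-1}2^{2-2B}<1$. Let $\epsilon\le\min\{\alpha^2,\alpha/(4B)\}$, and set
$$z=\epsilon\lambda^2,\qquad\theta=\min\Big\{1,\frac{B\log m}L\Big\},\qquad\delta=\theta z.$$
Then $2\delta k_1=2\theta\epsilon L/\alpha\le\frac12\log m$, so (\ref{high}) applies. There are two cases.

If $\theta=1$, then (\ref{low}), (\ref{high}) and (\ref{mean}) give
$$zE\big[\xi e^{z\xi}\big]\le\epsilon\lambda^2\big(C_1\lambda^{-2}+7\alpha^{-1}m^{1/2}\big)\le C_3\epsilon.$$
This is less than $1$ once $\epsilon$ is small enough.

If $\theta<1$, then $z\le(\alpha\lambda)^2=e^{-2L}$ implies $z^\theta\le m^{-2B}$. Also, $e^{\delta\xi}\le m^{1/4}$ when $\xi<k_1$. Hence
$$z^\theta E\big[\xi e^{\theta z\xi}\big]\le m^{-2B}\big(m^{5/4}+7\alpha^{-1}m^{1/2}\big)\le8\alpha^{-1}m^{2-2B}<1.$$

In both cases $\Psi(\epsilon\lambda^2)<1$, and we conclude that $z_*\ge\epsilon\min(\lambda_2,1/2)^2$. Finally, with positive probability $T$ contains a copy of $\mathbb Z$ through the root. The contact process on $\mathbb Z$ survives strongly for $\lambda>2$, by the Holley--Liggett bound and the complete convergence theorem; see Part I of Liggett (1999). Thus $\lambda_2\le2$, so $\min(\lambda_2,1/2)\ge\lambda_2/4$. This proves that $\lambda_2\le4\sqrt{z_*/\epsilon}$.
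\end{proof}

\bigskip
\begin{center}
{\bf {\Large References}}
\end{center}

\mn S. Bhamidi, D. Nam, O. Nguyen and A. Sly (2021). Survival and extinction of epidemics on random graphs with general degree. {\it Ann. Probab.}, {\bf 49}, 244--286.

\mn J. Fernley (2026). The local survival threshold of the contact process on regular and periodic trees. Preprint, arXiv:2611.37823.

\mn X. Huang (2020). Exponential growth and continuous phase transitions for the contact process on trees. {\it Electron. J. Probab.}, {\bf 25}, no. 77.

\mn X. Huang and R. Durrett (2020a). The contact process on random graphs and Galton--Watson trees. {\it ALEA}, {\bf 17}, 159--182.

\mn X. Huang and R. Durrett (2020b). The contact process on periodic trees. {\it Electron. Commun. Probab.}, {\bf 25}; arXiv:1909.10441.

\mn J. Komj\'athy, M. Seiler and D. Valesin (2026). How communities help epidemics persist. Preprint, arXiv:2611.27843.

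\mn T. M. Liggett (1996). Multiple transition points for the contact process on the binary tree. {\it Ann. Probab.}, {\bf 24}, 1675--1710.

\mn T. M. Liggett (1999). {\it Stochastic Interacting Systems: Contact, Voter and Exclusion Processes.} Springer, Berlin.

\mn T. M. Liggett, R. B. Schinazi and J. Schweinsberg (2008). A contact process with mutations on a tree. {\it Stochastic Process. Appl.}, {\bf 118}, 319--332.

\mn D. Nam, O. Nguyen and A. Sly (2022). Critical value asymptotics for the contact process on random graphs. {\it Trans. Amer. Math. Soc.}, {\bf 375}; arXiv:1910.13958.

\mn R. Pemantle (1992). The contact process on trees. {\it Ann. Probab.}, {\bf 20}, 2089--2116.

\mn R. Pemantle and A. M. Stacey (2001). The branching random walk and contact process on Galton--Watson and nonhomogeneous trees. {\it Ann. Probab.}, {\bf 29}, 1563--1590.

\mn M. Salzano and R. H. Schonmann (1998). A new proof that for the contact process on homogeneous trees local survival implies complete convergence. {\it Ann. Probab.}, {\bf 26}, 1251--1258.

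\mn A. M. Stacey (1996). The existence of an intermediate phase for the contact process on trees. {\it Ann. Probab.}, {\bf 24}, 1711--1726.

\end{document}
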